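\documentclass[11pt]{amsart}

\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.2in]{geometry}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\fz}{\mathfrak{z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\bI}{\mathbf{I}}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\IC}{IC}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
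\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{Cleanness and parity sheaves on the nilpotent cone}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Mautner's conjecture that cuspidal local systems on nilpotent orbits remain clean modulo a rather good prime. For pretty good primes, we show in all types that every irreducible equivariant local system on a nilpotent orbit extends to a parity sheaf, and that parabolic induction and restriction preserve parity. This settles a conjecture of Chatterjee. We also prove that all parity sheaves on the nilpotent cone are perverse, and match them with twisted Young modules of relative Weyl groups. The stalks are controlled through the reductive centralizer of a nilpotent element in a graded Lie algebra.
\end{abstract}

\maketitle

\section{Introduction}

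\subsection{Cuspidal local systems}
Let $G$ be a connected reductive group over $\C$, with Lie algebra $\g$ and nilpotent cone $\cN$. A \emph{pair} $(\cO,\cL)$ consists of a nilpotent orbit $j:\cO\hookrightarrow\cN$ and an irreducible $G$-equivariant local system on it. The pair is \emph{clean} if $j_!\cL\to j_*\cL$ is an isomorphism, all functors being derived. Equivalently, $H^*(\mathcal S_e\cap\cO,\cL)=0$ for the Slodowy slice $\mathcal S_e$ at every $e\in\overline\cO\setminus\cO$.

With coefficients of characteristic zero, Lusztig proved that cuspidal pairs are clean \cite{Lu86}. A prime $\ell$ is \emph{rather good} if it is good for $G$ and does not divide $|Z(G)/Z(G)^\circ|$. For such a prime and large enough coefficient fields, reduction modulo $\ell$ is a bijection on pairs. The reductions of Lusztig's cuspidal pairs are called \emph{$0$-cuspidal}.

Mautner conjectured that $0$-cuspidal pairs are clean. The conjecture is recorded by Achar, Henderson, Juteau and Riche \cite{AHJR3}, who prove it
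\begin{itemize}
\item when $\ell$ does not divide the order of the Weyl group;
\item in type $A$ and in the exceptional types;
\item for a few groups of small rank in types $B$, $C$, $D$.
\end{itemize}
Our first result is the general case.

\begin{theorem}\label{thm:clean}
If $\ell$ is rather good for $G$, then every $0$-cuspidal pair is clean.
\end{theorem}

In particular, the orthogonal decomposition of the equivariant derived category of $\cN$, deduced from the conjecture in \cite{AHJR3}, holds for all rather good primes.

\subsection{Parity sheaves}
Juteau, Mautner and Williamson introduced parity sheaves in \cite{JMW}. A pair has at most one parity sheaf, but existence is not automatic, and they raise the existence problem for $\cN$ in \cite[\S4.3]{JMW}. The theory requires the equivariant cohomology of each orbit to be even. So we assume that $\ell$ is \emph{pretty good} \cite{Her}, meaning rather good and prime to $|\pi_1([G,G])|$. Very good primes are pretty good, and so is every prime for $GL_n$.

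\begin{theorem}\label{thm:parity}
Let $\ell$ be pretty good for $G$, and take coefficients in a large enough finite field of characteristic $\ell$.
\begin{enumerate}
\item Every pair on $\cN$ has a parity sheaf.
\item Parabolic induction and restriction take parity complexes to parity complexes.
\item Every parity sheaf on $\cN$ is perverse.
\end{enumerate}
\end{theorem}

For $GL_n$, existence and perversity follow from the semismall resolutions of orbit closures \cite{JMW}. In the other classical types, Fresse's affine pavings \cite{Fre} give existence for constant local systems. Chatterjee conjectured that complexes induced from $0$-cuspidal pairs are parity \cite{Cha}, which is a case of (2). Her work on graded Lie algebras assumes this conjecture and Mautner's, and both assumptions can now be dropped. We recall that Achar and Chatterjee have announced work on parabolic induction for the classical groups, but we have not seen a written account.

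Part (3) comes from a classification, given in Theorem \ref{thm:young}. In the series of the Springer sheaf, for example, the parity sheaves are the indecomposable summands of the direct images of constant sheaves under the maps $T^*(G/P)\to\cN$.

\subsection{Reductive centralizers}
Let $\fs$ be an $\mathfrak{sl}_2$-triple through $e\in\cN$. Write $C(\fs)$ for its centralizer in $G$ and $A_G(e)$ for the component group of $C(\fs)$. Juteau, Levy and Sommers \cite{JLS} determine the singularities between adjacent special orbits from the action of $C(\fs)$ on the slice. The identity component accounts for the slices of dimension at least four in terms of a smaller Lie algebra, and the finite group $A_G(e)$ is then studied through its action on cohomology.

Our proof has a similar division, although we do not need their classification. We work in a graded piece $\g_n$, where the cocharacter contracting the slice at $x$ lies in $C(\fs)$. There are two cases.
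\begin{itemize}
\item If $C(\fs)^\circ$ is not central, then stalks at $x$ can be computed in a proper Levi subalgebra.
\item If $C(\fs)^\circ$ is central, then the orbit of $x$ is open and only $A_G(x)$ remains. Torsion in a stalk at $x$ gives a torsion endomorphism of degree one, and the first case shows that no such endomorphism exists.
\end{itemize}

The graded setting is Lusztig's \cite{Lu95}. Parts of Theorem \ref{thm:graded} were obtained in \cite{Cha} under the two conjectures. The passage from $\g_2$ to $\cN$ follows De Concini, Lusztig and Procesi \cite{DLP}. Maksimau \cite{Mak} proves evenness for Dynkin quivers by a similar reduction to open orbits. Our count of Young modules is modelled on the one for symmetric groups \cite{Gra}.

The functors we use are set up in \S\ref{sec:functors}, and the graded case is treated in \S\ref{sec:graded}. Theorem \ref{thm:clean} is proved in \S\ref{sec:mautner}, and Theorem \ref{thm:parity} in \S\ref{sec:cone} and \S\ref{sec:young}.

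\section{Background material}

\subsection{Coefficients}
Unless stated otherwise, $\ell$ is pretty good for $G$. It is then pretty good for every Levi subgroup. Let $K$ be a finite extension of $\mathbb Q_\ell$, with ring of integers $\Lambda$, uniformizer $\varpi$ and residue field $k$. We assume that $K$ and $k$ are splitting fields for the groups $A_L(e)$, for all Levi subgroups $L$, and for all subquotients of the Weyl group. Sheaves have coefficients in $\Lambda$ unless $K$ or $k$ is mentioned.

\begin{lemma}\label{lem:torsion}
For $e\in\cN$, the order of $A_G(e)$ is prime to $\ell$, and $H^*(BC(\fs)^\circ,\Lambda)$ is free and vanishes in odd degrees.
\end{lemma}

\begin{proof}
The first statement holds for all rather good primes \cite[\S2]{AHJR3}. For the second, by \cite{Bor} it suffices to show that every elementary abelian $\ell$-subgroup $B$ of $C(\fs)^\circ$ lies in a torus of $C(\fs)^\circ$.

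The centralizer in $G$ of an element of order $\ell$ is connected because $\ell\nmid|\pi_1([G,G])|$, and it is a Levi subgroup because $\ell$ is good \cite{Ste}. Repeating this, we see that $M=Z_G(B)$ is a Levi subgroup. As $\ell\nmid|Z(M)/Z(M)^\circ|$, we get $B\subset Z(M)^\circ$. This torus centralizes $\fs$, since $\fs\subset\fm$.
\end{proof}

If $A$ is one of these component groups, then $\Lambda[A]$ is a product of matrix algebras over $\Lambda$. So the irreducible representations over $K$, the indecomposable lattices over $\Lambda$ and the irreducible representations over $k$ are in bijection. We use the word pair in all three settings. A pair over $\Lambda$ is called cuspidal if it is cuspidal over $K$.

\subsection{Even complexes}\label{sub:even}
Let a group $H$ act on a variety $X$. We write $D_H(X)$ for the bounded constructible equivariant derived category and $\DD$ for Verdier duality. Suppose that there are finitely many orbits, and that the reductive quotient of each stabilizer is a reductive centralizer in a Levi subgroup of $G$.

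A complex $F$ is \emph{$*$-even} if the cohomology of each stalk is free and vanishes in odd degrees. It is \emph{$!$-even} if $\DD F$ is $*$-even, and \emph{even} if it is both. A \emph{parity complex} is a sum $F\oplus F'[1]$ with $F$ and $F'$ even. By Lemma \ref{lem:torsion}, the following results of \cite[\S2]{JMW} apply. The first two hold over $\Lambda$ and over $k$.
\begin{itemize}
\item[(P1)] If $F$ is $*$-even and $F'$ is $!$-even, then $\Hom^i(F,F')$ is free for all $i$ and is zero for odd $i$.
\item[(P2)] The category $D_H(X)$ is Krull--Schmidt. An indecomposable even complex is supported on the closure of one orbit $\cO$. Its restriction to $\cO$ is $\cL[2i]$ for a pair $(\cO,\cL)$, and this restriction determines it.
\item[(P3)] The functor $k\otimes_\Lambda(-)$ takes indecomposable even complexes to indecomposable even complexes. For $F,F'$ even, $\Hom(k\otimes F,k\otimes F')=k\otimes\Hom(F,F')$.
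\end{itemize}
If a complex as in (P2) exists, then its shift restricting to $\cL[\dim\cO]$ is the \emph{parity sheaf} of the pair.

\subsection{Results in characteristic zero}\label{sub:zero}
A \emph{cuspidal datum} $(L,\cC,\cL)$ consists of a Levi subgroup $L$ and a cuspidal pair for $L$. Choose a parabolic subgroup $P$ with Levi factor $L$ and nilradical $\fu$. For $x\in\cN$ put
$$\cP_x=\{gP\in G/P \mid g^{-1}x\in\cC+\fu\}.$$
This variety carries a local system $\dot\cL$ obtained from $\cL$. We use the following theorems of Lusztig; see \cite[\S\S2, 6, 9]{Lu84}, \cite[\S\S23, 24]{Lu86} and \cite[\S\S2, 8]{Lu88}.
\begin{itemize}
\item[(L1)] The orbit $\cC$ is distinguished in $\fl$, and $N_G(L)$ fixes $(\cC,\cL)$. The group $W=N_G(L)/L$ acts as a Weyl group on the center $\fz$ of $\fl$. Its parabolic subgroups are the groups $W_M=N_M(L)/L$ for the Levi subgroups $M\supset L$, and $W_M$ determines $M$.
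\item[(L2)] The pairs for $G$ are partitioned into series, one for each conjugacy class of cuspidal data. The series of $(L,\cC,\cL)$ is in bijection with $\Irr W$. It indexes the simple summands of the perverse sheaf induced over $K$ from $(\cC,\cL)$, and the multiplicities are the dimensions of the representations.
\item[(L3)] The groups $H^i_c(\cP_x,K\otimes\dot\cL)$ vanish for odd $i$. Each irreducible representation of $A_G(x)$ occurs in $H^*_c(\cP_x,K\otimes\dot\cL)$ for exactly one conjugacy class of cuspidal data.
\end{itemize}

\section{Induction and restriction}\label{sec:functors}

\subsection{The functors}
Let $H$ be a connected reductive group and $E$ a finite-dimensional representation of $H$. Let $\ba=(\mu,m)$, where $\mu$ is a cocharacter of $H$ and $m\in\Z$. Write $P_\mu=H^\mu\ltimes U_\mu$ for the parabolic subgroup on whose Lie algebra $\mu$ has nonnegative weights. Write $E_\ba$, $E_{>\ba}$, $E_{\geq\ba}$ for the sums of the $\mu$-weight spaces of weight $m$, $>m$, $\geq m$. The projection $q:E_{\geq\ba}\to E_\ba$ is $P_\mu$-equivariant, with $U_\mu$ acting trivially on $E_\ba$. The action map
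$$\pi:H\times^{P_\mu}E_{\geq\ba}\to E$$
is proper.

For $F\in D_H(E)$ and $F'\in D_{H^\mu}(E_\ba)$, define
$$\Res_\ba F=q_!(F|_{E_{\geq\ba}}),\qquad \Ind_\ba F'=\pi_*\widetilde{F'},$$
where $\widetilde{F'}$ is the $H$-equivariant complex whose restriction to $E_{\geq\ba}$ is $q^*F'$. These functors commute with change of coefficients and have the following properties.
\begin{itemize}
\item[(I1)] Up to even shifts, $\Ind_\ba$ commutes with $\DD$, and $\Res_\ba$ is left adjoint to $\Ind_\ba$.
\item[(I2)] If $\bb=(\nu,r)$ with $\nu$ a cocharacter of $H^\mu$, then $\Ind_\ba\Ind_\bb\cong\Ind_{N\ba+\bb}$ for $N\gg0$.
\item[(I3)] The complexes $\DD\Res_{(\mu,0)}F$ and $\Res_{(-\mu,0)}\DD F$ are isomorphic after forgetting equivariance.
\item[(I4)] If $x\in E_\ba$ and $x+E_{>\ba}\subset Hx$, then $(\Res_\ba F)_x$ is an even shift of $F_x$.
\end{itemize}
Here (I1) holds because $\pi$ is proper and $q$ is smooth. Property (I2) follows from base change and the equality $E_{\geq N\ba+\bb}=E_{>\ba}\oplus(E_\ba)_{\geq\bb}$. Property (I3) is Braden's theorem \cite{Bra}, which is valid for these coefficients. For (I4), note that the cohomology sheaves of $F$ are locally constant on the affine space $x+E_{>\ba}$.

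\subsection{A Mackey formula}
Let $\ba=(\mu,m)$ and $\bb=(\nu,r)$. After conjugating $\ba$, we may assume that $\mu$ and $\nu$ take values in one maximal torus $T$.

\begin{lemma}\label{lem:mackey}
For $F\in D_{H^\mu}(E_\ba)$, the complex $\Res_\bb\Ind_\ba F$ is an iterated extension of even shifts of complexes
$$\Ind_{w\ba}\Res_\bb({}^wF),\qquad w\in N_H(T).$$
In this expression $\Res_\bb$ is taken for $(H^{w\mu},E_{w\ba})$, and $\Ind_{w\ba}$ for $(H^\nu,E_\bb)$.
\end{lemma}

\begin{proof}
Write $P=P_\mu$, $L=H^\mu$ and $Q=P_\nu=M\ltimes V$. By base change, $\Res_\bb\Ind_\ba F$ is the direct image with compact supports of $\widetilde F$ under $\pi^{-1}(E_{\geq\bb})\to E_\bb$. Stratify the source by the $Q$-orbits on $H/P$. Each orbit contains a point $wP$. Replacing $\ba$ by $w\ba$, it is enough to treat the orbit of the base point.

Put $D=E_{\geq\ba}\cap E_{\geq\bb}$ and $D'=E_{\geq\ba}\cap E_\bb$. The stratum is $Q\times^{Q\cap P}D$, and its map to $E_\bb$ factors as
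$$Q\times^{Q\cap P}D\xrightarrow{\ f\ }M\times^{M\cap P}D'\longrightarrow E_\bb .$$
The second arrow is the one defining $\Ind_\ba$ for $(M,E_\bb)$. So we must show that $(f_!\widetilde F)|_{D'}$ is an even shift of the pull-back of $\Res_\bb F$ from $E_\ba\cap E_\bb$. The forgetful functor from $D_{M\cap P}(D')$ to $D_{M\cap L}(D')$ is fully faithful, so we may work $(M\cap L)$-equivariantly.

Let $V^-=V\cap U_{-\mu}$. Then
$$f^{-1}(D')=V\times^{V\cap P}D=V^-\times D,\qquad
D=D'\oplus(E_\ba\cap E_{>\bb})\oplus(E_{>\ba}\cap E_{>\bb}).$$
On this variety $f$ is the projection to $D'$, and $\widetilde F$ is pulled back from $E_\ba\cap E_{\geq\bb}$. Integration over the affine spaces $V^-$ and $E_{>\ba}\cap E_{>\bb}$ gives an even shift. Integration over $E_\ba\cap E_{>\bb}$ gives the pull-back of $\Res_\bb F$.
\end{proof}

\section{Graded Lie algebras}\label{sec:graded}

Fix a cocharacter $\chi$ of $G$ and an integer $n>0$. Let $\g=\bigoplus\g_i$ be the weight decomposition and let $G_0=G^\chi$. The group $G_0$ has finitely many orbits on $\g_n$, all consisting of nilpotent elements \cite{Lu95}. In this section $(H,E)=(G_0,\g_n)$.

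The functors attached to $(\mu,m)$ equal those attached to $(n\mu-m\chi,0)$. So it is enough to consider data $(\nu,0)$, and we write $\Ind_\nu$, $\Res_\nu$ and $E_{>\nu}$. The functors go between $D_{L_0}(\fl_n)$ and $D_{G_0}(\g_n)$, where $L=G^\nu$ is a Levi subgroup containing the image of $\chi$. If $\nu$ is central in $G$, they are the identity.

\subsection{The action of the reductive centralizer}
Let $x\in\g_n$ and $\cO=G_0x$. Choose an $\mathfrak{sl}_2$-triple $\fs=(x,h,y)$ with $h\in\g_0$ and $y\in\g_{-n}$, taking $\fs=0$ if $x=0$. Let $\chi_x$ be the cocharacter with derivative $h$, and put
$$\nu_x=n\chi_x-2\chi,\qquad M=G^{\nu_x}.$$
Then $\nu_x$ is a cocharacter of $C(\fs)\cap G_0$. It has negative weights on $\g_n\cap\g^y$, so its inverse contracts the graded Slodowy slice $x+(\g_n\cap\g^y)$ to $x$.

\begin{lemma}\label{lem:centralizer}
\begin{enumerate}
\item[(a)] The orbit $M_0x$ is open in $\fm_n$, with stabilizer $C(\fs)\cap M$. This group is also the reductive quotient of the stabilizer of $x$ in $G_0$. The map $\pi$ for $(\nu_x,0)$ has image $\overline\cO$ and is an isomorphism over $\cO$.
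\item[(b)] If $x$ is not distinguished in $\g$, then $G_0$ has a cocharacter $\nu$ which fixes $x$, is not central in $G$, and satisfies $x+E_{>\nu}\subset\cO$.
\item[(c)] If $x$ is distinguished in $\g$, then $\nu_x$ is central, $\cO$ is open, and the stabilizer of $x$ in $G_0/Z(G)^\circ$ is $A_G(x)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $P\subset G_0$ be the parabolic subgroup of $\nu_x$, and $U$ its unipotent radical. Then $P$ is also the parabolic subgroup of $\chi_x$ in $G_0$. The spaces $\fm_n$ and $E_{>\nu_x}$ are the parts of $\g_n$ of $h$-weight $2$ and $>2$. By $\mathfrak{sl}_2$-theory, $[\fm_0,x]=\fm_n$ and $[\operatorname{Lie}U,x]=E_{>\nu_x}$. Hence $M_0x$ is open in $\fm_n$. Orbits of unipotent groups on affine varieties are closed, so $Ux=x+E_{>\nu_x}$.

The centralizer of $x$ in $G$ is the semidirect product of $C(\fs)$ and a unipotent group, and it lies in the parabolic subgroup of $\chi_x$. Both factors are normalized by $\chi$. Taking $\chi$-fixed points gives the statements about stabilizers, and shows that the stabilizer in $G_0$ lies in $P$. Therefore the dense $G_0$-orbit in the source of $\pi$ maps isomorphically to $\cO$. Its complement has smaller dimension and is $G_0$-stable, so its image misses $\cO$. This proves (a).

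For (b), take $\nu=\nu_x$ if this is not central. Otherwise $M=G$, so $\cO$ is open and $C(\fs)\subset G_0$. Take any noncentral cocharacter $\nu$ of $C(\fs)$. It contracts $x+E_{>\nu}$ to $x$, so this affine space lies in the open orbit.

In (c) we have $C(\fs)^\circ=Z(G)^\circ$. So $M=G$, and (a) applies.
\end{proof}

By (a), the results of \S\ref{sub:even} hold for $\g_n$.

\subsection{Standard complexes}
Let $\nu$ be a cocharacter of $G_0$, let $L=G^\nu$, and let $(\cC,\cL)$ be a cuspidal pair for $L$. Write $\cL_n$ for the restriction of $j_!\cL$ to $\fl_n$. By (L1) and Lemma \ref{lem:centralizer}(c), either $\cL_n=0$, or $\cL_n$ is the extension by zero of a pair on the open orbit of $\fl_n$. We call $\Ind_\nu\cL_n$ a \emph{standard complex}, and we call it \emph{proper} if $L\neq G$. By (I2), induction takes standard complexes to standard complexes.

\begin{lemma}\label{lem:rational}
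Let $x\in\g_n$, and suppose that $\nu_x$ is central.
\begin{enumerate}
\item[(a)] If $F$ is standard, then $K\otimes H^i(F_x)=0$ for odd $i$.
\item[(b)] Every irreducible representation of $A_G(x)$ occurs in $K\otimes H^*(F_x)$ for some standard $F$.
\item[(c)] If $F$ is a proper standard complex, then no cuspidal representation of $A_G(x)$ occurs in $K\otimes H^*(F_x)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take a cuspidal datum and the variety $\cP_x$ of \S\ref{sub:zero}. The local system $\cL$ is equivariant for the square of the scaling action. Hence $C(\fs)\times\C^*$ acts on $(\cP_x,\dot\cL)$, with $\C^*$ acting on $G/P$ through $\chi_x$.

By (L3), the $\C^*$-equivariant cohomology with compact supports of $(\cP_x,K\otimes\dot\cL)$ is even and free over $H^*(B\C^*,K)$. The localization theorem then shows that $H^*_c(\cP_x^{\C^*},K\otimes\dot\cL)$ is even. It also shows that this space is isomorphic to $H^*_c(\cP_x,K\otimes\dot\cL)$ as an ungraded $A_G(x)$-module.

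Since $\nu_x$ is central, the fixed points on $G/P$ are the conjugates of $P$ which contain the image of $\chi$. They form finitely many closed $G_0$-orbits. Each orbit contributes to $H^*_c(\cP_x^{\C^*},\dot\cL)$ the cohomology at $x$ of a standard complex, built from a conjugate of the given datum. Every standard complex arises in this way. All three statements now follow from (L3).
\end{proof}

\subsection{Evenness and cleanness}

\begin{theorem}\label{thm:graded}
\begin{enumerate}
\item[(a)] Every standard complex on $\g_n$ is even.
\item[(b)] Every pair on $\g_n$ has a parity sheaf. Up to shift, it is a direct summand of a standard complex.
\item[(c)] All the functors $\Ind_\nu$ and $\Res_\nu$ preserve even complexes.
\item[(d)] If $(\cC,\cL)$ is a cuspidal pair for $G$, then $\cL|_{\cC\cap\g_n}$ is clean on $\g_n$.
\end{enumerate}
\end{theorem}

\begin{proof}
We use induction on $\dim G$. Assume the theorem for all proper Levi subgroups containing the image of $\chi$.

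\smallskip
\emph{Step 1: elements which are not distinguished.}
Let $F=\Ind_\mu F'$, with $\mu$ noncentral and $F'$ even. For every noncentral $\nu$, Lemma \ref{lem:mackey} and part (c) for proper Levi subgroups show that
\begin{equation}\label{eq:res}
\Res_\nu F\text{ is even.}
\end{equation}
By Lemma \ref{lem:centralizer}(b) and (I4), $F$ is $*$-even at every element which is not distinguished. By (I1), the same is true of $\DD F$. Moreover, adjunction, (P1) and \eqref{eq:res} with $\nu=\mu$ give
\begin{equation}\label{eq:odd}
\Hom^1(F,F)=0.
\end{equation}

\smallskip
\emph{Step 2: distinguished elements.}
Let $F$ be a proper standard complex. Step 1 applies to $F$, by part (a) for its Levi subgroup. Suppose that $x\in\g_n$ is distinguished. Its orbit $\cO$ is open, and no element outside $\cO$ is distinguished. Let $i$ be the inclusion of the complement. By Step 1, $i^*F$ is $*$-even and $i^!F$ is $!$-even. In the exact sequence
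$$\Hom^1(F,F)\longrightarrow\Hom^1(F|_\cO,F|_\cO)\longrightarrow\Hom^2(i^*F,i^!F),$$
the first term is zero by \eqref{eq:odd}, and the last is free by (P1). So the middle term is torsion-free.

By construction, $F$ is equivariant for $G_0/Z(G)^\circ$. By Lemma \ref{lem:centralizer}(c), $F|_\cO$ therefore comes from a bounded complex of finitely generated $\Lambda[A_G(x)]$-modules. This ring is a product of matrix algebras over $\Lambda$. So the complex is a sum of shifts of lattices $N$ and of modules $N/\varpi^aN$, where $N$ is a nonzero lattice and $a\geq1$.

Suppose that a summand of the second kind occurs. The extension
$$0\to N/\varpi^aN\to N/\varpi^{2a}N\to N/\varpi^aN\to0$$
then defines a torsion element of $\Hom^1(F|_\cO,F|_\cO)$. This element is nonzero, as one sees on the stalk at $x$, because the extension does not split over $\Lambda$. This is a contradiction.

Hence $H^*(F_x)$ is free, and it is even by Lemma \ref{lem:rational}(a). As $\cO$ is open and smooth, $\DD F$ is also $*$-even on $\cO$. Together with Step 1, this shows that every proper standard complex is even.

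Let $\nu$ be noncentral and $L=G^\nu$. By (P2) and part (b) for $L$, every even complex on $\fl_n$ is a sum of even shifts of summands of standard complexes. So $\Ind_\nu$ preserves even complexes.

\smallskip
\emph{Step 3: cuspidal pairs for $G$.}
Let $(\cC,\cL)$ be cuspidal for $G$, and let $x\in\cO=\cC\cap\g_n$. Let $\nu$ be noncentral and $L=G^\nu$. Take a standard complex $F'$ on $\fl_n$, and put $F=\Ind_\nu F'$.

By Step 2 the modules $H^i(F_x)$ are lattices. By Lemma \ref{lem:rational}(c), none of them has $\cL_x$ as a summand. The identity component of the stabilizer of $x$ is the central torus $Z(G)^\circ$, so $A_G(x)$ acts trivially on the cohomology of its classifying space. It follows that
$$\Hom^*(\cL_n,F)=\Hom^*(\cL|_\cO,F|_\cO)=0.$$
By adjunction, $\Hom^*(\Res_\nu\cL_n,F')=0$.

Part (b) for $L$ and induction on supports show that the summands of standard complexes generate $D_{L_0}(\fl_n)$ as a triangulated category. Therefore
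\begin{equation}\label{eq:cusp}
\Res_\nu\cL_n=0\quad\text{for every noncentral }\nu.
\end{equation}
By (I3), the same holds for $\DD\cL_n$. No element outside $\cO$ is distinguished, so Lemma \ref{lem:centralizer}(b) and (I4) show that the stalks of $\DD\cL_n$ vanish outside $\cO$. This says that $\cL|_\cO$ is clean, which is (d). In particular $\cL_n$ is even, and the proof of (a) is complete.

\smallskip
\emph{Step 4: existence of parity sheaves.}
Let $(\cO,\cL)$ be any pair on $\g_n$, and let $x\in\cO$.

Suppose that $\nu_x$ is not central. By Lemma \ref{lem:centralizer}(a), $\cL$ restricts to a pair on $M_0x$. Part (b) for $M$ gives an even extension $F'$ of this pair to $\fm_n$, which up to shift is a summand of a standard complex. By the same lemma, $\Ind_{\nu_x}F'$ is supported on $\overline\cO$ and restricts to $\cL$ on $\cO$. It is even, and up to shift it is a summand of a standard complex. One of its indecomposable summands gives the parity sheaf.

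Suppose that $\nu_x$ is central. Then $\cO$ is open. By Lemma \ref{lem:rational}(b), part (a) and (P2), some indecomposable summand of a standard complex restricts to a shift of $\cL$ on $\cO$. This proves (b).

\smallskip
\emph{Step 5: restriction.}
By \eqref{eq:res} and \eqref{eq:cusp}, $\Res_\nu$ takes standard complexes to even complexes when $\nu$ is noncentral. By (b) and (P2), it preserves all even complexes. With Step 2, this proves (c).
\end{proof}

\section{A conjecture of Mautner}\label{sec:mautner}

From now on we apply \S\ref{sec:functors} to $(H,E)=(G,\g)$. Let $e\in\cN$ and $\cO=Ge$. Grade $\g$ by the cocharacter $\chi_e$ of an $\mathfrak{sl}_2$-triple through $e$, and put $\ba_e=(\chi_e,2)$. The map $\pi$ for $\ba_e$ is the Jacobson--Morozov resolution
$$G\times^{P_{\chi_e}}\g_{\geq2}\to\overline\cO .$$
We recall its standard properties. The orbit $G_0e=\cO\cap\g_2$ is open in $\g_2$, with stabilizer $C(\fs)$. The space $e+\g_{>2}$ lies in $\cO$. The preimage of $\cO$ is $G\times^{P_{\chi_e}}(G_0e+\g_{>2})$, and it maps isomorphically to $\cO$.

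\begin{proof}[Proof of Theorem \ref{thm:clean}]
Let $\ell$ be rather good and let $(\cO,\cL)$ be a cuspidal pair over $\Lambda$. It is enough to show that this pair is clean, since $j_!$ and $j_*$ commute with reduction modulo $\varpi$.

We first reduce to a pretty good prime. Suppose that $\g$ has a simple factor $\mathfrak{sl}_d$. The center of $SL_d$ acts faithfully on $\cL$ \cite[\S10]{Lu84}, and it acts through $Z(G)/Z(G)^\circ$. So $\ell\nmid d$. Hence $\ell$ is very good for the simply connected cover of $[G,G]$. Replacing $G$ by this cover changes neither $\cO$ nor the underlying local system.

Take $e\in\cO$, and let $j':G_0e\hookrightarrow\g_2$ and $\cL'=\cL|_{G_0e}$. Base change along the smooth projection and properness of $\pi$ give
$$\Ind_{\ba_e}j'_!\cL'\cong j_!\cL,\qquad \Ind_{\ba_e}j'_*\cL'\cong j_*\cL .$$
By Theorem \ref{thm:graded}(d), $j'_!\cL'\cong j'_*\cL'$. So the stalks of $j_*\cL$ vanish outside $\cO$.
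\end{proof}

\begin{remark}
Some condition on $\ell$ is needed. For $SL_2$ and $\ell=2$, the cuspidal local system reduces to the constant one, which is not clean.
\end{remark}

\section{Parity sheaves on the nilpotent cone}\label{sec:cone}

If $\ba=(\mu,m)$ with $m>0$, then $\g_{\geq\ba}\subset\cN$. So $\Ind_\ba$ takes values in $D_G(\cN)$.

\begin{proposition}\label{prop:cone}
If $m>0$ and $F$ is an even complex on $\g_\ba$, then $\Ind_\ba F$ is even.
\end{proposition}

\begin{proof}
Let $e\in\cN$. By (I4), the stalk of $\Ind_\ba F$ at $e$ is an even shift of the stalk of $\Res_{\ba_e}\Ind_\ba F$. By Lemma \ref{lem:mackey}, the latter complex is an iterated extension of even shifts of complexes $\Ind_{w\ba}\Res_{\ba_e}({}^wF)$. Here restriction is taken in the degree $m$ part of the grading by $w\mu$, and induction in the degree $2$ part of the grading by $\chi_e$. Both functors preserve even complexes by Theorem \ref{thm:graded}(c). So $\Ind_\ba F$ is $*$-even. By (I1), it is also $!$-even.
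\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:parity}(1) and (2)]
We first work over $\Lambda$. Let $(\cO,\cL)$ be a pair and $e\in\cO$. By Theorem \ref{thm:graded}(b), $\cL|_{G_0e}$ extends to an even complex $F$ on $\g_2$. The complex $\Ind_{\ba_e}F$ is even by Proposition \ref{prop:cone}. It is supported on $\overline\cO$ and restricts to $\cL$ on $\cO$. This proves existence.

It also shows that every even complex on $\cN$ is a sum of even shifts of summands of complexes $\Ind_{(\mu,m)}F$, with $m>0$ and $F$ even. The same holds for Levi subgroups, so it suffices to check (2) on such complexes.

Up to an even shift, parabolic induction and restriction are $\Ind_{(\zeta,0)}$ and $\Res_{(\zeta,0)}$, where $L=G^\zeta$ is the Levi subgroup. For a cocharacter $\mu$ of $L$, (I2) gives
$$\Ind_{(\zeta,0)}\Ind_{(\mu,m)}F\cong\Ind_{(N\zeta+\mu,m)}F,$$
which is even by Proposition \ref{prop:cone}. For a cocharacter $\mu$ of $G$, Lemma \ref{lem:mackey} shows that $\Res_{(\zeta,0)}\Ind_{(\mu,m)}F$ is an iterated extension of even shifts of complexes $\Ind_{(w\mu,m)}\Res_{(\zeta,0)}({}^wF)$. These are even by Theorem \ref{thm:graded}(c) and Proposition \ref{prop:cone} for $L$.

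By (P3), every pair has a parity sheaf over $k$. By (P2), every even complex over $k$ is then the reduction of one over $\Lambda$. So (2) holds over $k$ as well.
\end{proof}

\begin{corollary}
Let $\ell$ be a good prime for $\g$, and let $\ba=(\mu,m)$ with $m>0$. The $\Z_\ell$-cohomology of every fiber of $G\times^{P_\mu}\g_{\geq\ba}\to\cN$ is torsion-free and vanishes in odd degrees.
\end{corollary}

\begin{proof}
The fibers do not change if we replace $\ba$ by a positive multiple, or $G$ by another group with the same root system. So we may assume that $G$ is a product of general linear groups and of simple groups not of type $A$. Then $\ell$ is pretty good. Apply Proposition \ref{prop:cone} to the constant sheaf.
\end{proof}

This includes the fibers of all Jacobson--Morozov resolutions and of all the maps $T^*(G/P)\to\cN$.

\section{Young modules and perversity}\label{sec:young}

In this section the coefficients are in $k$. We construct as many perverse parity sheaves as there are pairs.

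\subsection{Counting Young modules}
Let $W$ be a Weyl group for which $\ell$ is good. Call a parabolic subgroup \emph{$\ell$-parabolic} if each of its irreducible factors has type $A_{\ell^r-1}$ for some $r\geq1$. The trivial subgroup is included.

\begin{lemma}\label{lem:count}
For each conjugacy class of $\ell$-parabolic subgroups, choose a representative $W'$ and a character $\lambda:W'\to k^\times$ fixed by $N_W(W')$. The modules $\Ind_{W'}^W\lambda$ together have at least $|\Irr W|$ non-isomorphic indecomposable summands.
\end{lemma}

\begin{proof}
Let $u\in W$ be an $\ell$-element, and let $W'$ be the smallest parabolic subgroup containing it. We claim that $W'$ is $\ell$-parabolic.

The component $v$ of $u$ in an irreducible factor of $W'$ has no nonzero fixed vector in the reflection representation of that factor. So its characteristic polynomial is a product of cyclotomic polynomials of order $\ell^i$ with $i\geq1$. Hence $\det(1-v)$ is a power of $\ell$, and $\ell-1$ divides the rank. As $1-v$ maps the weight lattice into the root lattice, the index of connection divides $\det(1-v)$. Since $\ell$ is good, this excludes types $B$, $C$, $D$, $E_6$ and $E_7$. The Weyl groups $G_2$ and $F_4$ have order prime to $\ell$. For $E_8$ we would need $\ell=7$, and $6$ does not divide $8$. So the factor is a symmetric group and $v$ is a full cycle, whose length is a power of $\ell$. This proves the claim.

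The products of full cycles form one conjugacy class in $W'$. So the classes of $\ell$-elements of $W$ are in bijection with the classes of $\ell$-parabolic subgroups. For the same reason, with $N=N_W(W')$, the map $C_W(u)\to N/W'$ is surjective. Its kernel $C_{W'}(u)$ is an $\ell$-group. Write $l(\Gamma)$ for the number of $\ell$-regular classes of a finite group $\Gamma$. Decomposing elements into their $\ell$-parts and $\ell'$-parts, we find
\begin{equation}\label{eq:count}
|\Irr W|=\sum_u l(C_W(u))=\sum_{W'}l(N_W(W')/W').
\end{equation}

The subgroup $W'$ has a complement in $N$ \cite{How}, so $\lambda$ extends to a character $\tilde\lambda$ of $N$. Then $\Ind_{W'}^N\lambda\cong\tilde\lambda\otimes k[N/W']$. This module has $l(N/W')$ non-isomorphic indecomposable summands $\tilde\lambda\otimes Q$, where $Q$ runs over the indecomposable projective $k[N/W']$-modules.

Let $D$ be a Sylow $\ell$-subgroup of $W'$. The modules $\tilde\lambda\otimes Q$ are relatively $D$-projective, and $D$ acts trivially on them. So they have vertex $D$. The group $D$ contains a product of full cycles, so $W'$ is the smallest parabolic subgroup containing $D$. In particular $N_W(D)\subset N$. The Green correspondence now gives $l(N/W')$ non-isomorphic summands of $\Ind_{W'}^W\lambda$ with vertex $D$. Non-conjugate subgroups $W'$ give non-conjugate vertices, and we conclude by \eqref{eq:count}.
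\end{proof}

\subsection{The Fourier transform}
Fix a cuspidal datum $(L,\cC,\cL)$, reduced modulo $\ell$, and put $W=N_G(L)/L$. For a Levi subgroup $M\subset G$, let $\bI_M^G$ denote parabolic induction shifted by $\dim G-\dim M$. This functor is transitive, is exact on perverse sheaves, and commutes with the Fourier transform $\TT$ \cite[\S2]{AHJR1}. Put
$$\bI_G=\bI_L^G(\IC(\cC,\cL)).$$
This is an even complex, by Theorem \ref{thm:clean} and Theorem \ref{thm:parity}(2).

Let $\fz^\circ$ be the set of elements of $\fz$ whose centralizer is $\fl$. Put
$$\widetilde Y=G\times^L(\cC+\fz^\circ),\qquad Y=G\cdot(\cC+\fz^\circ).$$
The map $p:\widetilde Y\to Y$ is a Galois covering with group $W$. By \cite[\S2]{AHJR1} and \cite[\S3]{AHJR2}, there is a local system $\overline\cL$ on $Y$ such that $p^*\overline\cL$ is absolutely irreducible and
$$\TT\bI_G\cong\IC(Y,\overline\cL\otimes p_*k).$$
For a finite-dimensional $kW$-module $V$, let $\underline V$ be the associated local system on $Y$, and define
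$$\Phi_G(V)=\TT^{-1}\IC(Y,\overline\cL\otimes\underline V).$$
Then $\Phi_G(kW)=\bI_G$. The functor $\Phi_G$ is fully faithful and preserves injections and surjections, so it also preserves images. The simple quotients of $\bI_G$ are the objects $\Phi_G(V)$ with $V$ simple.

We need the following part of the classification of cuspidal data \cite{Lu84}. Let $G$ be quasi-simple and $L\neq G$. If $L$ is a torus, then $W$ is the Weyl group of $G$. Otherwise $W$ has type $A$ if $G$ has type $A$, type $B$ if $G$ has type $B$, $C$ or $D$, type $G_2$ if $G$ has type $E_6$, and type $F_4$ if $G$ has type $E_7$. No other cases occur. In particular, $\ell$ is always good for $W$.

\begin{lemma}\label{lem:source}
Let $M\supset L$ be a Levi subgroup such that $W_M$ is $\ell$-parabolic. There is a character $\lambda_M$ of $W_M$, fixed by $N_W(W_M)$, such that $\Phi_G(\Ind_{W_M}^W\lambda_M)$ is even.
\end{lemma}

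\begin{proof}
By the classification, each simple factor of $\fm$ either lies in $\fl$ or has type $A$. For $\ell=2$ this holds because all factors of $\g$ have type $A$.

Consider a factor $\mathfrak{sl}_{dm}$ not contained in $\fl$. It meets $\fl$ in a Levi subalgebra with $m$ blocks of size $d$, and the center of $SL_{dm}$ acts on $\cL$ by a character $\xi$ of order $d$. As in \S\ref{sec:mautner}, $\ell\nmid d$. The series over $K$ consists of the orbits all of whose parts are divisible by $d$, each with one local system. The smallest is $[d^m]$, and it corresponds to a one-dimensional representation \cite[\S5]{LS}. Each orbit in the boundary of $[d^m]$ has a part smaller than $d$. So the identity component of its stabilizer contains a central element $z$ with $\xi(z)\neq1$. Since $\xi(z)-1$ is a unit in $\Lambda$, the local system on $[d^m]$ is clean over $\Lambda$.

Take the external product of these pairs with the cuspidal pairs on the remaining factors. It is the unique pair on $M\cdot\cC$ in the series of $(L,\cC,\cL)$ for $M$. It is clean over $\Lambda$, by the above and \S\ref{sec:mautner}. Let $S$ be the corresponding simple perverse sheaf over $k$. It is even, and its isomorphism class is fixed by $N_G(L)\cap N_G(M)$.

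By (P1), (P3) and (L2), the space $\Hom(\bI_M,S)$ has dimension one. So $S$ is a simple quotient of $\bI_M$, and $S=\Phi_M(V)$ with $\dim V=1$. Now $V$ is the image of an endomorphism of $kW_M$, so $S$ is the image of an endomorphism of $\bI_M$. By exactness, $\bI_M^GS$ is the image of an endomorphism of $\bI_G$. Hence $\bI_M^GS=\Phi_G(V')$ for some $kW$-module $V'$.

To find $V'$, restrict the induced complex of $\TT S$ to $Y$. Over $Y$, the proper map defining this complex restricts, on the support, to the covering
$$p':\widetilde Y/W_M=G\times^M\bigl(M\cdot(\cC+\fz^\circ)\bigr)\to Y.$$
So $\overline\cL\otimes\underline{V'}=p'_*\mathcal M$, where $\mathcal M$ is the local system given by $\TT S$. As $\dim V=1$, the pull-back of $\mathcal M$ to $\widetilde Y$ is the absolutely irreducible local system $p^*\overline\cL$. Therefore $\mathcal M$ is the twist of $p'^*\overline\cL$ by a unique character $\lambda_M$ of $W_M$. The projection formula gives $V'=\Ind_{W_M}^W\lambda_M$.

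The group $N_W(W_M)=(N_G(L)\cap N_G(M))/L$ acts on $\widetilde Y/W_M$ over $Y$. It fixes the classes of $\mathcal M$ and of $p'^*\overline\cL$, so it fixes $\lambda_M$. Finally, $\bI_M^GS$ is even by Theorem \ref{thm:parity}(2).
\end{proof}

\subsection{The classification}
Choose one $M$ for each conjugacy class of $\ell$-parabolic subgroups $W_M$. By a \emph{twisted Young module} of the cuspidal datum we mean an indecomposable summand of one of the modules $\Ind_{W_M}^W\lambda_M$.

\begin{theorem}\label{thm:young}
The assignment $V\mapsto\Phi_G(V)$ is a bijection from the isomorphism classes of twisted Young modules, taken over all conjugacy classes of cuspidal data, to the parity sheaves on $\cN$. In particular, every parity sheaf on $\cN$ is perverse.
\end{theorem}

\begin{proof}
Let $V$ be a twisted Young module. The perverse sheaf $\Phi_G(V)$ is indecomposable because $\Phi_G$ is fully faithful, and it is even by Lemma \ref{lem:source}. By (P2), it is the parity sheaf of a pair. Non-isomorphic modules for one datum give non-isomorphic sheaves.

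Let $\bI_G$ and $\bI'_G$ come from non-conjugate data. Over $K$ they have no common constituent, by (L2). So $\Hom(\bI_G,\bI'_G)=0$ over $k$, by (P1) and (P3). Every $kW$-module is a quotient of a free module and embeds in one. Hence $\Phi_G(V)$ is a quotient of a sum of copies of $\bI_G$ and embeds in such a sum. It follows that non-conjugate data give non-isomorphic sheaves.

By Lemma \ref{lem:count}, we have found at least $\sum|\Irr W|$ distinct parity sheaves, where the sum is over the classes of cuspidal data. By (L2), this sum is the number of pairs. Each pair has only one parity sheaf, so there are no others.
\end{proof}

This proves Theorem \ref{thm:parity}(3).

\begin{remark}
If $L$ is a maximal torus, the sheaf $S$ in Lemma \ref{lem:source} is the skyscraper at $0$. Then $\bI_M^GS$ is the direct image of the shifted constant sheaf on $T^*(G/P)$, where $P$ has Levi factor $M$. So all parity sheaves in this series are summands of such direct images, and it is enough to take those $M$ whose simple factors have type $A_{\ell^r-1}$.
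\end{remark}

\end{document}
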